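\documentclass[reqno, english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Two-coloured copies of $K_4$ in edge-coloured complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Ramsey's theorem, every $q$-edge-colouring of a large enough complete graph contains a $K_4$ with at most two colours. The question of how many vertices are needed goes back to Erd\H{o}s and Gy\'arf\'as, and Fox and Sudakov showed in 2008 that $2^{O(q)}$ suffice. We prove that $2^{q^{29/30+o(1)}}$ vertices suffice, so the answer is not exponential. Equivalently, the Erd\H{o}s--Gy\'arf\'as function satisfies the superlogarithmic bound $f(n,4,3)\ge(\log n)^{30/29-o(1)}$.
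\end{abstract}

\maketitle

\section{Introduction}
The classical way to bound a multicolour Ramsey number is to pass to smaller and smaller vertex sets, getting rid of one colour at a time (see \cite{Mor} for a recent survey of the area). Each step loses at least a constant factor, so with $q$ colours the resulting bound is at least exponential in $q$. For monochromatic triangles this is unavoidable, as one sees by colouring each pair from $\{0,1\}^q$ with the first coordinate in which the two strings differ. In fact, multicolour Ramsey numbers of fixed odd cycles are now known to be superexponential (see \cite{Ste} and the references there).

Much less is understood if the clique we look for may use a few colours. Let $f(n,p,s)$ be the least number of colours in an edge-colouring of $K_n$ in which every $K_p$ receives at least $s$ colours. This function was introduced by Erd\H{o}s and Shelah \cite{Erd} and studied systematically by Erd\H{o}s and Gy\'arf\'as \cite{EG}, who drew particular attention to the case $f(n,4,3)$. We shall work with its inverse. Call an edge-colouring \emph{good} if every $K_4$ receives at least three colours, and let $F(q)$ be the largest $n$ for which $K_n$ has a good colouring with at most $q$ colours.

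A construction of Mubayi \cite{Mub} shows that $F(q)\ge 2^{\Omega(\log^2q)}$. In the other direction, the usual bound for a monochromatic $K_4$ gives $F(q)\le q^{O(q)}$. Kostochka and Mubayi \cite{KM} improved this to $(\log q)^{O(q)}$, and Fox and Sudakov \cite{FS} then proved that $F(q)\le 2^{O(q)}$. The colouring of $\{0,1\}^q$ above is not good, and these bounds leave the following basic question open (cf.\ \cite{FS,CFLSgrid}).

\begin{problem}\label{prob}
Does $F(q)$ grow exponentially in $q$? That is, is $f(n,4,3)=\Theta(\log n)$?
\end{problem}

\noindent Conlon, Fox, Lee and Sudakov \cite{CFLSgrid} answered a relaxed version, in which one only asks for two colours whose union has chromatic number at least four. They showed that $2^{O(\sqrt{q\log q})}$ vertices are then enough. Lee and Tran \cite{LT} obtained subexponential bounds for unions of any fixed number $d\ge 2$ of colours and chromatic number $2^d$. These arguments do not produce a clique.

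Our main result answers Problem~\ref{prob} in the negative.

\begin{theorem}\label{thm:main}
Let $\eps>0$ and let $q$ be sufficiently large in terms of $\eps$. If $n\ge 2^{q^{29/30+\eps}}$, then every $q$-edge-colouring of $K_n$ contains a $K_4$ with at most two colours. Consequently,
\[
f(n,4,3)\ge(\log n)^{30/29-o(1)}.
\]
\end{theorem}

\noindent As far as we know, it was open even whether $F(q)=2^{o(q)}$.

One step of the proof adapts a count which Gir\~ao and Hunter \cite{GH} used to find short monochromatic odd cycles. They cut the colour classes into bipartite pieces and discard sides of the large pieces at random. Unless the large pieces cover almost all the vertices, convexity shows that too many vertices survive. We use the same count to show that a colouring which resembles that of $\{0,1\}^q$ keeps splitting into balanced bipartite pieces, even while we cut it up at random. An energy increment argument then finds two pieces which together contain a two-coloured $K_4$. If no large part of the colouring has this form, we find a large rainbow clique instead. Dependent random choice, which was brought to this problem in \cite{KM,FS}, then lets us remove all the colours of that clique at once.

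\section{Preliminary lemmas}

All logarithms are to base $2$. A clique is \emph{rainbow} if its edges have distinct colours. For a non-empty finite set $X$ and any set $I$, we write $\mu_X(I):=|I\cap X|/|X|$.

We begin with a standard form of dependent random choice (see \cite{DRC}).

\begin{lemma}\label{lem:drc}
Let $q\ge 2$, $t\ge1$ and $n\ge(2q)^2$. In every $q$-edge-colouring of $K_n$ there are a colour and a set $U$ of at least $\sqrt n-1$ vertices such that any $t$ vertices of $U$ have at least $(2q)^{-4t}n$ common neighbours in that colour.
\end{lemma}

\begin{proof}
Put $\delta:=1/(2q)$. The most frequent colour has average degree at least $(n-1)/q\ge\delta n$, and we take all neighbourhoods in this colour. Let $s:=\lfloor \log n/(2\log(2q))\rfloor\ge1$, so that $n^{-1/2}\le\delta^s\le n^{-1/4}$.

Let $U_0$ be the common neighbourhood of $s$ independent uniformly random vertices. By convexity, $\EE|U_0|\ge\delta^sn\ge\sqrt n$. Call a $t$-set bad if it has fewer than $\delta^{4t}n$ common neighbours. The expected number of bad $t$-sets inside $U_0$ is at most $n^t\delta^{4ts}\le1$. Hence, for some outcome, deleting one vertex from each bad $t$-set in $U_0$ leaves at least $\sqrt n-1$ vertices.
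\end{proof}

The next two lemmas describe colourings without a rainbow $K_t$. The first is a greedy embedding argument in the style of Erd\H{o}s and Hajnal \cite{EH}.

\begin{lemma}\label{lem:pair}
Let $q\ge2$, $t\ge3$ and $0<\eta<1$. Suppose that the complete graph on a set $W$ of at least $t$ vertices is $q$-edge-coloured with no rainbow $K_t$. Then there are disjoint sets $A,B\subset W$, each of size at least $(\eta/(2q^2))^t|W|$, and a set $K$ of at most $t^2$ colours, such that every vertex of $A$ sends at most $\eta|B|$ edges with colours outside $K$ to $B$.
\end{lemma}

\begin{proof}
Take disjoint sets $W_1,\dots,W_t\subset W$ of size $\lfloor|W|/t\rfloor\ge2^{-t}|W|$. For $i=1,\dots,t-1$ in turn, we try to choose a vertex $x_i\in W_i$ and colours $c_{ij}$, for $i<j\le t$, with two properties. The colours should differ from each other and from all colours chosen at earlier steps, and $x_i$ should send at least $\eta|W_j|/q$ edges of colour $c_{ij}$ to $W_j$. If this is possible, we replace each $W_j$ with $j>i$ by the set of its vertices joined to $x_i$ in colour $c_{ij}$. Throughout, every $W_j$ has size at least $(\eta/(2q))^t|W|>0$.

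If all the steps succeed, then $x_1,\dots,x_{t-1}$ and any vertex of $W_t$ form a rainbow $K_t$. So some step $i$ fails. For each $x\in W_i$, choose admissible colours $c_{i,i+1},c_{i,i+2},\dots$ for $x$ greedily, until we reach an index $j$ for which there is none. There are at most $q^t$ sequences of fewer than $t$ colours. Thus some set $A\subset W_i$ of size at least $q^{-t}|W_i|$ consists of vertices giving the same sequence, and hence the same $j$.

Let $B:=W_j$, and let $K$ consist of the colours in this sequence and those chosen at earlier steps. For every $x\in A$, each colour outside $K$ appears on fewer than $\eta|B|/q$ edges from $x$ to $B$. Summing over these colours completes the proof.
\end{proof}

Given sets of colours $K_1,\dots,K_L$, a \emph{cube of type $(K_1,\dots,K_L)$} is a set of $2^L$ vertices, identified with $\{0,1\}^L$, in which any two strings that first differ in coordinate $j$ are joined in a colour from $K_j$. We call it an \emph{$(L,C)$-cube} if $|K_j|\le C$ for every $j$. To find one, we adapt a counting argument for binary trees due to Pach, Solymosi and Tardos \cite{PST}.

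\begin{lemma}\label{lem:findcube}
Let $q\ge2$, $t\ge3$ and $L,h\ge1$ be integers with $2^h>(hq^{t^2})^L$. If $n\ge(2^{h+2}q^2)^{th}$, then every $q$-edge-colouring of $K_n$ contains a rainbow $K_t$ or an $(L,t^2)$-cube.
\end{lemma}

\begin{proof}
Suppose there is no rainbow $K_t$, and write $C:=t^2$ and $\lambda:=(2^{h+2}q^2)^t$. A \emph{$0$-tree} is a single vertex. An \emph{$i$-tree} is a union of two disjoint $(i-1)$-trees with at most $C$ colours on the edges between them.

We first show by induction that, for $0\le i\le h$, every set of at least $\lambda^i$ vertices contains an $i$-tree. This is clear for $i=0$. For $i\ge1$, Lemma~\ref{lem:pair} with $\eta:=2^{-h}$ gives $A$, $B$ and $K$ with $|A|,|B|\ge2\lambda^{i-1}$. Take an $(i-1)$-tree $T_0\subset A$. At most $2^{i-1}\eta|B|\le|B|/2$ vertices of $B$ send an edge with a colour outside $K$ to $T_0$. The other vertices of $B$ contain an $(i-1)$-tree $T_1$, and $T_0\cup T_1$ is an $i$-tree. In particular, $K_n$ contains an $h$-tree.

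For an $i$-tree $T$, let $\cS(T)$ be the set of all sequences $((i_1,K_1),\dots,(i_\ell,K_\ell))$ such that $i\ge i_1>\dots>i_\ell\ge1$, each $K_j$ is a non-empty set of at most $C$ colours, and $T$ contains a cube of type $(K_1,\dots,K_\ell)$. We include the empty sequence. Suppose that $T$ is formed from the $(i-1)$-trees $T_0$ and $T_1$, and let $K$ be the set of colours between them. Then $\cS(T)$ contains $\cS(T_0)\cup\cS(T_1)$. It also contains the sequence obtained by putting $(i,K)$ in front of any member of $\cS(T_0)\cap\cS(T_1)$, and these sequences are new because they use the index $i$. Therefore $|\cS(T)|\ge|\cS(T_0)|+|\cS(T_1)|$.

It follows that an $h$-tree $T$ has $|\cS(T)|\ge2^h$. There are at most $\sum_{\ell<L}(hq^C)^\ell\le(hq^C)^L<2^h$ sequences of length less than $L$. So $T$ contains an $(\ell,C)$-cube with $\ell\ge L$, and fixing its last $\ell-L$ coordinates gives an $(L,C)$-cube.
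\end{proof}

Our remaining task is to bound the dimension of a cube in a good colouring. We start with the count of Gir\~ao and Hunter \cite[Lemma~2.3]{GH} (see also Hansel \cite{Han}). We need a version in which the sides are chosen with a bias and may be cut into several parts.

\begin{lemma}\label{lem:sides}
Let $\cP_0,\dots,\cP_L$ be partitions of a set $Q$ of size $2^L$, where $\cP_0=\{Q\}$ and $\cP_L$ consists of singletons. Suppose that at step $j$ we obtain $\cP_j$ from $\cP_{j-1}$ as follows. Each cell $X$ is divided into two sides $A_X$ and $B_X$, with $0\le|A_X|\le|B_X|$. Some cells are \emph{marked}, and each side of a marked cell is cut further into at most $C$ parts.

For $x\in Q$, let $d(x)$ be the number of steps at which $x$ lies in the side $A_X$ of its cell, and let $m(x)$ be the number of steps at which its cell is marked. If $d$ and $m$ are the averages of these quantities over $Q$, then
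\[
d\log3+m\log C\ge L\log(3/2).
\]
\end{lemma}

\begin{proof}
Independently for every step and every cell $X$ at that step, keep $A_X$ with probability $1/4$ and keep $B_X$ otherwise. If $X$ is marked, keep only one uniformly random part of the chosen side. Say that $x\in Q$ survives if it is kept at every step. Any two elements are separated at some step, so at most one survives. Taking expectations and using convexity, we get
\[
1\ge\sum_{x\in Q}(3/4)^L3^{-d(x)}C^{-m(x)}\ge(3/2)^L3^{-d}C^{-m}.\qedhere
\]
\end{proof}

The following simple fact says that a large set spanning few edges must be unevenly spread over the neighbourhoods of the vertices.

\begin{lemma}\label{lem:uneven}
Let $G$ be a graph on $X$, let $I\subset X$ and let $\tau>0$. For independent uniformly random $x,x',z\in X$, put $\beta:=\PP(xx'\in G)$, $\beta_I:=\PP(xx'\in G[I])$ and
\[
V_G(I):=\EE_z\Big[\mu_X(N(z))\big(\mu_{N(z)}(I)-\mu_X(I)\big)^2\Big],
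\]
where isolated vertices $z$ contribute zero. Then
\[
\beta\,\mu_X(I)^2\le\beta\tau^2+4\beta_I+\frac4\tau V_G(I).
\]
\end{lemma}

\begin{proof}
Write $\alpha:=\mu_X(I)$. We may assume that $\beta>0$ and $\alpha\ge\tau$. Let $(u,w)$ be a uniformly random ordered edge of $G$, and let $g:=\mu_{N(u)}(I)=\PP(w\in I\mid u)$. Then $v:=\EE(g-\alpha)^2=V_G(I)/\beta$. Expanding the square shows that we always have
\[
g\ge\frac\alpha2-\frac{(g-\alpha)^2}{2\alpha}.
\]
Hence $\PP(u\in I)=\PP(w\in I)=\EE g\ge\alpha/2-v/(2\alpha)$. Using the same pointwise bound again,
\[
\frac{\beta_I}{\beta}=\EE\big[1_I(u)\,g\big]\ge\frac\alpha2\,\PP(u\in I)-\frac v{2\alpha}\ge\frac{\alpha^2}4-\frac v4-\frac v{2\alpha}\ge\frac{\alpha^2}4-\frac v\tau,
\]
which implies the lemma.
\end{proof}

We now set up the energy increment. Refining a partition by the neighbourhoods of random vertices is a known device in the regularity method (see e.g.\ \cite{Ish}). Let $Q$ be a finite set and let $\chi\colon Q\times Q\to[C]$ be symmetric. For non-empty $X,Y\subset Q$, define
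\[
\cE(X,Y):=\PP\big(\chi\text{ is constant on }\{x,x'\}\times\{y,y'\}\big),
\]
where $x,x'\in X$ and $y,y'\in Y$ are independent and uniformly random. Note that $\cE(X,Y)=\cE(Y,X)$. If $\delta_a$ is the density of $\chi^{-1}(a)$ in $X\times Y$, then two applications of the Cauchy--Schwarz inequality, followed by convexity, give
\begin{equation}\label{eq:lower}
\cE(X,Y)\ge\sum_{a\in[C]}\delta_a^4\ge C^{-3}.
\end{equation}
Write $I_a(y,y'):=\{x\in Q:\chi(x,y)=\chi(x,y')=a\}$, so that $\cE(X,Y)=\EE_{y,y'}\sum_a\mu_X(I_a(y,y'))^2$. For every partition $\cW$ of $X$ we therefore have
\begin{multline}\label{eq:variance}
\sum_{W\in\cW}\mu_X(W)\cE(W,Y)-\cE(X,Y)\\
=\EE_{y,y'}\sum_{a\in[C]}\sum_{W\in\cW}\mu_X(W)\big(\mu_W(I_a(y,y'))-\mu_X(I_a(y,y'))\big)^2\ge0.
\end{multline}

Suppose further that $G_1,\dots,G_C$ are edge-disjoint graphs on $Q$. Let $\beta_b(X)$ be the probability that two independent uniformly random elements of $X$ are adjacent in $G_b$. For $z\in X$, let $\cW(X,z)$ be the partition of $X$ into the sets $X\cap N_{G_b}(z)$, $b\in[C]$, and the set of remaining elements, with empty parts discarded. Finally, let $\Delta(X,Y)$ be the average over $z\in X$ of the quantity \eqref{eq:variance} with $\cW=\cW(X,z)$.

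\begin{lemma}\label{lem:increment}
Suppose there are no $b\in[C]$ and edges $xx'\in G_b[X]$, $yy'\in G_b[Y]$ for which $\chi$ is constant on $\{x,x'\}\times\{y,y'\}$. Then
\[
\Delta(X,Y)+\Delta(Y,X)\ge\frac1{128C^5}\sum_{b\in[C]}\beta_b(X)\beta_b(Y).
\]
\end{lemma}

\begin{proof}
Take $x,x'\in X$ and $y,y'\in Y$ at random as above, and put
\[
\Delta_b:=\EE_{y,y'}\sum_aV_{G_b[X]}\big(X\cap I_a(y,y')\big),\qquad
\Delta'_b:=\EE_{x,x'}\sum_aV_{G_b[Y]}\big(Y\cap I_a(x,x')\big).
\]
By \eqref{eq:variance}, we have $\Delta(X,Y)\ge\sum_b\Delta_b$ and $\Delta(Y,X)\ge\sum_b\Delta_b'$.

Fix $b$, and write $\beta:=\beta_b(X)$, $\beta':=\beta_b(Y)$ and $\tau:=1/(4C^2)$. Let $\cE_b$ be the probability that $yy'\in G_b$ and $\chi$ is constant on $\{x,x'\}\times\{y,y'\}$. Apply Lemma~\ref{lem:uneven} to $G_b[Y]$ and the set $Y\cap I_a(x,x')$. Summing over $a$ and averaging over $x,x'$ gives
\begin{equation}\label{eq:first}
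\beta'\cE(X,Y)\le\beta'C\tau^2+4\cE_b+\frac4\tau\Delta_b'.
\end{equation}

Whenever $yy'\in G_b$, our assumption says that each set $X\cap I_a(y,y')$ is independent in $G_b$. Apply Lemma~\ref{lem:uneven} to $G_b[X]$ and these sets, sum over $a$, multiply by the indicator of $yy'\in G_b$, and average over $y,y'$. This gives
\begin{equation}\label{eq:second}
\beta\cE_b\le\beta\beta'C\tau^2+\frac4\tau\Delta_b.
\end{equation}
Multiplying \eqref{eq:first} by $\beta\le1$ and using \eqref{eq:lower} and \eqref{eq:second}, we obtain
\[
\frac{\beta\beta'}{C^3}\le5\beta\beta'C\tau^2+\frac{16}\tau(\Delta_b+\Delta_b')=\frac{5\beta\beta'}{16C^3}+64C^2(\Delta_b+\Delta'_b).
\]
Thus $\Delta_b+\Delta_b'\ge\beta\beta'/(128C^5)$, and it remains to sum over $b$.
\end{proof}

We can now prove the central lemma.

\begin{lemma}\label{lem:cube}
If $C\ge2$ and $L\ge10^5C^6\log C$, then every $(L,C)$-cube contains a $K_4$ with at most two colours.
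\end{lemma}

\begin{proof}
Suppose that $Q=\{0,1\}^L$ is an $(L,C)$-cube of type $(K_1,\dots,K_L)$ whose colouring is good. For each $j$, number the colours of $K_j$ with distinct elements of $[C]$. If $x$ and $y$ first differ in coordinate $j$, let $\chi(x,y)$ be the number given to the colour of $xy$ in $K_j$. Set $\chi(x,x):=1$.

We build random partitions $\cP_0=\{Q\},\cP_1,\dots,\cP_L$ of $Q$, such that the strings in any cell of $\cP_j$ agree in their first $j$ coordinates. At step $j$, we take $G_b$ to be the graph of pairs $xx'$ which first differ in coordinate $j$ and have $\chi(x,x')=b$. The notation $\beta_b$, $\cW$ and $\Delta$ refers to the graphs of the step under discussion. Mark each cell $X\in\cP_{j-1}$ independently with probability $\rho:=1/(10\log C)$. If $X$ is unmarked, divide it into two sides according to the $j$th coordinate. If $X$ is marked, choose $z\in X$ uniformly at random and divide $X$ according to $\cW(X,z)$. In the latter case the side containing $z$ is one part, and the opposite side is cut into at most $C$ parts. So every outcome satisfies the hypotheses of Lemma~\ref{lem:sides}.

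We first show that the cells are fairly balanced on average. Let $X_j$ be the cell of $\cP_{j-1}$ containing an independent uniformly random element of $Q$, and put $\sigma_j:=\EE\sum_b\beta_b(X_j)$. If the smaller side of a cell $X$ has size $\theta|X|$, then $\sum_b\beta_b(X)=2\theta(1-\theta)\ge\theta$. In the notation of Lemma~\ref{lem:sides} we have $\EE m=\rho L$, and therefore
\begin{equation}\label{eq:balanced}
\sum_{j=1}^L\sigma_j\ge\EE d\ge\frac{\log(3/2)-1/10}{\log3}\,L\ge\frac L4.
\end{equation}

Next, for partitions $\cP$ and $\cP'$ of $Q$, let
\[
\cE(\cP,\cP'):=\sum_{X\in\cP}\sum_{Y\in\cP'}\mu_Q(X)\mu_Q(Y)\cE(X,Y)\in[0,1].
\]
By \eqref{eq:variance} and symmetry, this does not decrease when either partition is refined. Let $\cP'_0,\dots,\cP'_L$ and $Y_1,\dots,Y_L$ be an independent copy of our random partitions and cells, and put $E_j:=\EE\,\cE(\cP_j,\cP'_j)$. Since each cell is marked with probability $\rho$, and $X_j$ and $Y_j$ are independent with the same distribution,
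\begin{equation}\label{eq:step}
\begin{split}
E_j-E_{j-1}&\ge\EE\,\cE(\cP_j,\cP'_{j-1})-E_{j-1}\\
&\ge\rho\,\EE\,\Delta(X_j,Y_j)=\frac\rho2\,\EE\big[\Delta(X_j,Y_j)+\Delta(Y_j,X_j)\big].
\end{split}
\end{equation}

With probability $1-2^{1-j}$, the cells $X_j$ and $Y_j$ have different prefixes of length $j-1$. In that case all pairs in $X_j\times Y_j$ first differ in the same coordinate, so the value of $\chi$ determines their colour. Edges $xx'\in G_b[X_j]$ and $yy'\in G_b[Y_j]$ with $\chi$ constant on $\{x,x'\}\times\{y,y'\}$ would then span a $K_4$ with at most two colours. So Lemma~\ref{lem:increment} applies to $X_j$ and $Y_j$. The sum $\sum_b\beta_b(X_j)\beta_b(Y_j)$ is always at most $1$, and its expectation is $\sum_b(\EE\beta_b(X_j))^2\ge\sigma_j^2/C$. As $\Delta$ is always non-negative, \eqref{eq:step} yields
\[
E_j-E_{j-1}\ge\frac{\rho}{256C^5}\left(\frac{\sigma_j^2}C-2^{1-j}\right).
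\]
By \eqref{eq:balanced} and the Cauchy--Schwarz inequality, $\sum_j\sigma_j^2\ge L/16$. Summing over $j$, we get
\[
1\ge\frac\rho{256C^5}\left(\frac L{16C}-2\right).
\]
Hence $L\le32C+40960\,C^6\log C<10^5C^6\log C$, a contradiction.
\end{proof}

\section{Proof of main theorem}

Fix $0<\gamma<1/30$. We show by induction on $q$ that
\[
\log F(q)\le Dq^{1-\gamma}
\]
for a suitable constant $D=D(\gamma)\ge1$. Since $\gamma$ can be taken arbitrarily close to $1/30$, this gives the first assertion of Theorem~\ref{thm:main}. The second follows because $n\le F(f(n,4,3))$.

We have $F(0)=1$, and $F(q)$ is finite by Ramsey's theorem. So by taking $D$ large we may assume that $q$ is large in terms of $\gamma$ alone. Suppose for a contradiction that $K_n$ has a good colouring with at most $q$ colours, where $\log n>Dq^{1-\gamma}\ge q^{1-\gamma}$. Set
\[
t:=\lceil20q^\gamma\log(2q)\rceil,\qquad C:=t^2,\qquad L:=\lceil10^5C^6\log C\rceil,\qquad h:=2CL\lceil\log q\rceil.
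\]

By Lemma~\ref{lem:drc}, there are a colour, say red, and a set $U$ of at least $\sqrt n-1$ vertices in which any $t$ vertices have at least $(2q)^{-4t}n$ common red neighbours. We check that Lemma~\ref{lem:findcube} applies inside $U$. We have $t=q^{\gamma+o(1)}$ and $h=q^{14\gamma+o(1)}<q$, so $(hq^C)^L<q^{2CL}\le2^h$. Also, since $29\gamma<1-\gamma$,
\[
\log\big((2^{h+2}q^2)^{th}\big)=q^{29\gamma+o(1)}<\tfrac13q^{1-\gamma}\le\log|U|.
\]
Thus $U$ contains a rainbow $K_t$ or an $(L,C)$-cube. The colouring is good, so Lemma~\ref{lem:cube} rules out the cube.

Let $T\subset U$ span a rainbow $K_t$, and let $Z$ be its common red neighbourhood in $K_n$. If an edge $xx'$ inside $T$ had the same colour as an edge $yy'$ inside $Z$, then $x,x',y,y'$ would span only that colour and red. So at most $q-\binom t2$ colours appear inside $Z$. By the induction hypothesis and the concavity of $u\mapsto u^{1-\gamma}$,
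\begin{align*}
\log n&\le4t\log(2q)+D\Big(q-\tbinom t2\Big)^{1-\gamma}\\
&\le Dq^{1-\gamma}+4t\log(2q)-(1-\gamma)\tbinom t2q^{-\gamma}.
\end{align*}
Finally, $(1-\gamma)\binom t2q^{-\gamma}\ge t^2q^{-\gamma}/4\ge5t\log(2q)$. Hence $\log n<Dq^{1-\gamma}$, and this contradiction completes the proof. \qed

\section{Concluding remarks}

The order of growth of $F(q)$ remains open, the bounds now being
\[
2^{\Omega(\log^2q)}\le F(q)\le2^{q^{29/30+o(1)}}.
\]
We have not tried to optimise the exponent $29/30$. Our induction pays a factor of $2^{\Theta(t\log q)}$ to remove $\binom t2$ colours, so it cannot by itself go below $2^{\sqrt q}$. On the other hand, for fixed $t$, Lemmas~\ref{lem:findcube} and~\ref{lem:cube} show that a good $q$-edge-colouring with no rainbow $K_t$ has at most $2^{O_t(\log^2q)}$ vertices. Any construction which improves the order of the exponent in Mubayi's bound must therefore contain arbitrarily large rainbow cliques.

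For larger cliques, Conlon, Fox, Lee and Sudakov \cite{CFLSeg} proved that $f(n,p,p-1)=n^{o(1)}$ for every fixed $p$. The colouring of $\{0,1\}^q$ from the introduction gives $f(n,3,2)\le\lceil\log n\rceil$. Our theorem implies that no larger $p$ admits a logarithmic bound.

\begin{proposition}
For every fixed $p\ge4$, we have $f(n,p,p-1)\ge(\log n)^{30/29-o(1)}$.
\end{proposition}

\begin{proof}
Fix $\eps>0$, let $q$ be large, and consider a $q$-edge-colouring of $K_n$ with $n\ge(2q)^{p-4}2^{q^{29/30+\eps}}$. Choose a vertex, pass to its largest monochromatic neighbourhood, and repeat until $p-4$ vertices have been chosen. Each step loses a factor of at most $2q$, so by Theorem~\ref{thm:main} the final set contains a $K_4$ with at most two colours. Together with the chosen vertices, it forms a $K_p$ with at most $p-2$ colours.

Since $f(n,p,p-1)$ tends to infinity with $n$, it follows that $q=f(n,p,p-1)$ satisfies $\log n\le q^{29/30+\eps}+p\log(2q)$ for all large $n$.
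\end{proof}

In the colouring of $\{0,1\}^q$, every $K_p$ receives at least $\lceil\log p\rceil$ colours, so $f(n,2^d,d)\le\lceil\log n\rceil$ for all $d$. It would be interesting to know whether $f(n,2^d,d+1)/\log n$ tends to infinity for every $d\ge2$, as Lee and Tran \cite{LT} showed for the chromatic version. Theorem~\ref{thm:main} settles the case $d=2$, and we do not know the answer for any $d\ge3$.

\end{document}
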